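\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sb}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\I}{\mathrm i}
\newcommand{\md}{\mathrm d}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

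\begin{document}

\title[Ray transforms on compact symmetric spaces]{Ray transforms of tensor fields on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact Riemannian symmetric space $M$, the ray transform integrates a rank $m$ symmetric tensor field over closed geodesics. We find all pairs $(M,m)$, $m\ge1$, for which its null-space consists of potential fields. This property fails exactly when $M$ has a simply connected irreducible direct factor with root system $C_n$ and $m\ge2n-1$. In particular, $M$ is infinitesimally rigid if and only if no round sphere of dimension at least two is a direct factor of $M$. We also classify the irreducible spaces of compact type that are rigid in the sense of Guillemin: they are the adjoint spaces whose root system is not $A_r$, $r\ge2$. The proofs combine momentum ray transforms with invariant theory.
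\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian symmetric space. We identify a smooth rank $m$ symmetric tensor field $f$ on $M$ with the function $f(x,\xi)=\la f(x),\xi^m\ra$ on $TM$. The {\it ray transform} of $f$ is
\begin{equation}
(If)(\gamma)=\int_0^1 f\big(\gamma(t),\dot\gamma(t)\big)\,\md t,
\label{1.1}
\end{equation}
where $\gamma$ runs over closed geodesics parameterized with period $1$. The {\it flat Radon transform} is
\begin{equation}
(Rf)(T,\xi)=\int_T f(x,\xi)\,\md x,
\label{1.2}
\end{equation}
where $T$ is a maximal flat totally geodesic torus and $\xi$ is a parallel vector field on $T$. The {\it inner derivative} $d$ is the symmetrized covariant derivative; on $TM$ it is the derivative along the geodesic flow. Both transforms annihilate {\it potential} fields $f=du$. A transform is {\it s-injective in rank $m$} if it annihilates no other rank $m$ fields.

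The case $m=2$ comes from geometry. The first variation of a family of metrics that preserves the closed geodesics and their lengths is annihilated by $I$. By a theorem of Guillemin \cite{Gu}, the first variation of an isospectral deformation of a space of compact type is annihilated by $R$. Accordingly, $M$ is called {\it infinitesimally rigid} if $I$ is s-injective in rank $2$, and {\it rigid in the sense of Guillemin} if $R$ is. The problem of deciding which spaces have these properties is the subject of the monograph by Gasqui and Goldschmidt \cite{GG}.

Spheres are not infinitesimally rigid. Michel \cite{M1,M2} proved infinitesimal rigidity of real projective spaces and flat tori, and Tsukamoto \cite{Ts} that of the other projective spaces different from spheres. Gasqui and Goldschmidt treated complex quadrics, Grassmannians and certain products \cite{GG,GG1}. They also proved Guillemin rigidity for Grassmannians of $k$-planes in a space of dimension different from $2k$, and found that it fails for some spaces carrying an invariant cubic form \cite{GG2}. For arbitrary $m$, the results known to us concern flat tori and projective spaces \cite{M2,BE,EG}. The case of functions is settled in \cite{KTV} for $I$ and in \cite{GJ} for $R$. To our knowledge, no classification was available for $m=2$, for either transform.

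Our starting point is the work of Krishnan, Manna, Sahoo and Sharafutdinov \cite{KMSS} on the Euclidean {\it momentum ray transforms}, in which the integrand carries a weight $t^k$. They extend the transforms to all direction vectors and differentiate in the direction. This removes the indices of a tensor one at a time, so that $m+1$ moments determine a rank $m$ field. We carry the moments over to closed geodesics, with three goals:

(1) To find all pairs $(M,m)$, $m\ge1$, for which $I$ is s-injective.

(2) To exhibit non-potential fields annihilated by $I$ in all other cases.

(3) To find all irreducible spaces of compact type that are rigid in the sense of Guillemin.

The first two goals are reached in Theorem \ref{Th1}. The transform $I$ fails to be s-injective exactly when $M$ has a simply connected irreducible direct factor with root system $C_n$ and $m\ge 2n-1$. For $m=2$, only sphere factors remain. The third goal is reached in Theorem \ref{Th2}: the rigid spaces are the adjoint ones whose root system is not $A_r$, $r\ge2$. We do not study $R$ in ranks $m\ge3$, and we obtain no stability estimates.

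Section \ref{Prelim} translates the problems into algebra and shows that the first moment of a field with $If=0$ extends to a rational function of the direction. In Section \ref{Ray} we decide when its poles can be removed. The tools there are the Kostant--Rallis theory \cite{KR} and a multiplicity formula of McGovern \cite{Mc}. In Section \ref{Flat}, the index-removing identity of \cite{KMSS} lets us pass from $Rf=0$ to $If=0$. Harmonic analysis and restriction to totally geodesic subspaces are used in these problems already in \cite{GG}. For recent work on the kernel of $d$ on symmetric spaces, as opposed to its range, see \cite{MN,KT}.

\section{Preliminaries}\label{Prelim}

\subsection{Basic properties of compact symmetric spaces}

We refer to \cite[Chapters V--VII]{He} for the structure theory. Write $M=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. Let $K_0$ be the identity component of $K$, and let $\fg=\fk\oplus\fp$ be the decomposition defined by the involution $\theta$. The metric on $\fp$ extends to an invariant scalar product on $\fg$.

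Fix a maximal abelian subspace $\fa\subset\fp$, put $r=\dim\fa$, and identify $\fa^*$ with $\fa$. A vector of a complex $G$-module has {\it weight} $\lambda\in\fa^*$ if each $H\in\fa$ acts on it by $\I\lambda(H)$. The nonzero weights of $\fg_\C$ form the root system $\Sigma$, with root spaces $\fg_\alpha$ and Weyl group $W$. The zero weight space is $\fl=(\fl\cap\fk_\C)\oplus\fa_\C$. Let $\Sigma_0$ be the system of indivisible roots and $Q$ the group generated by $\Sigma$. We have $\fp=\Ad(K_0)\fa$ and $G=K_0\exp(\fa)K_0$.

The set $\Gamma=\{H\in\fa\mid\exp H\in K\}$ is a lattice. The geodesics of period $1$ are the curves $g\exp(tH)o$ with $g\in G$ and $H\in\Gamma$. For $\alpha\in\Sigma$, the vector $2\pi\alpha/|\alpha|^2$ belongs to $\Gamma$, and its geodesic is closed already in the universal cover. Put
$$
\Gamma^*=\{\lambda\mid\lambda(\Gamma)\subset2\pi\Z\},\qquad
F=\exp\{H\in\fa\mid\alpha(H)\in\pi\Z\ \mbox{for all}\ \alpha\in\Sigma\}.
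$$
Let $\widetilde K$ be the group of all $g\in G$ such that $\Ad g$ commutes with $\theta$. It contains $K$ and the center of $G$. The decomposition $G=K_0\exp(\fa)K_0$ gives $\widetilde K=K_0F$. Hence $K=K_0\exp\Gamma$ is normal in $\widetilde K$, $2Q\subset\Gamma^*$, and $\widetilde K/K$ is an abelian group with character group $\Gamma^*/2Q$. A space of compact type is {\it adjoint} if $K=\widetilde K$, i.e., if $\Gamma^*=2Q$.

We call $M_1$ a {\it $C_n$-factor} of $M$ if $M$ is isometric to $M_1\times M_2$, where $M_1$ is simply connected and irreducible with root system $C_n$. Here $M_2$ may be a point, $C_1=A_1$ and $C_2=B_2$. The long roots $\pm\alpha_1,\dots,\pm\alpha_n$ of $M_1$ lie on orthogonal lines, and its other roots are $(\pm\alpha_i\pm\alpha_j)/2$, $i\ne j$.

\begin{lemma}\label{L2.1}
If $\lambda\in\Gamma^*\setminus2Q$ is proportional to a root $\alpha$, then $\alpha$ is a long root of a $C_n$-factor and $\lambda\equiv\alpha\pmod{2Q}$.
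\end{lemma}

\begin{proof}
We have $\la\lambda,\beta\ra/|\beta|^2\in\Z$ for all $\beta\in\Sigma$. So $\lambda=k\alpha$ with an integer $k$, which must be odd. Thus $\alpha\in\Gamma^*\setminus 2Q$, and all Cartan integers $2\la\alpha,\beta\ra/|\beta|^2$ are even. By the classification of root systems, $\alpha$ is a longest root of a component of type $C_n$ or $BC_n$. The second case is excluded because $\alpha\notin2Q$.

By $W$-invariance, all $\alpha_i$ belong to $\Gamma^*$. Hence the projection of any $H\in\Gamma$ to the span of the $\alpha_i$ is an integer combination of the vectors $2\pi\alpha_i/|\alpha_i|^2$. Write the universal cover as $M_1\times\widetilde M_2$, where $M_1$ corresponds to our component. The points over $o$ are fixed by the connected isotropy group, so they are the endpoints of the lifted geodesics $\exp(tH)o$, $0\le t\le 1$, $H\in\Gamma$. They therefore have the same projection to $M_1$. Deck transformations commute with transvections, so they act on the second factor only.
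\end{proof}

Long roots of one $C_n$-factor are congruent modulo $2Q$, while long roots of different factors are not.

\subsection{Complex direction vectors}

Let $\bG$ be the adjoint group of $\fg_\C$ and $\bK$ the full subgroup of its $\theta$-fixed elements. Then $\bK$ is the complexification of $\Ad\widetilde K$. Superscripts denote centralizers in the complex groups and spaces. By Chevalley's theorem, restriction to $\fa$ identifies the algebra $\Ac$ of invariant polynomials on $\fp$ with $\C[\fa]^W$. Let $p_1,\dots,p_r$ be free homogeneous generators of $\Ac$, and put
$$
p=(p_1,\dots,p_r):\fp_\C\to\C^r,\qquad \Delta=\prod_{\alpha\in\Sigma}\alpha\in\Ac .
$$
A vector $\xi\in\fp_\C$ is {\it regular} if $\dim\fp^\xi=r$. Since $\dim\fk^\xi-\dim\fp^\xi$ does not depend on $\xi$, this is equivalent to $\dim\fg^\xi=\dim\fl$.

We use the following results of Kostant and Rallis \cite{KR}. The center of $\fg$ lies in $\fa$ and only adds parameters to them.

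\begin{itemize}
\item[(K1)] $\C[\fp]$ is a free graded $\Ac$-module.
\item[(K2)] Every fiber of $p$ has pure codimension $r$. Its regular points form one $\bK$-orbit, which is dense in the fiber. At a regular point $\xi$, the gradients $\nabla p_i(\xi)$ form a basis of $\fp^\xi$.
\item[(K3)] If $\Delta(\xi)\ne0$, then $\xi$ is conjugate under the identity component of $\bK$ to a regular vector of $\fa_\C$.
\item[(K4)] For the simple roots $\beta_i$, there are $\mathfrak{sl}_2$-triples $(h_i,E_i,-\theta E_i)$ with $h_i\in\fa_\C$ and $E_i\in\fg_{\beta_i}$. They are Chevalley generators of a semisimple subalgebra with root system $\Sigma_0$.
\end{itemize}

A complete intersection that is smooth on a dense subset is reduced. So (K2) implies that a polynomial vanishing on the $\bK$-orbit of a regular $\xi$ belongs to the ideal generated by the $p_i-p_i(\xi)$.

A {\it root subalgebra} for $\alpha\in\Sigma_0$ is a subalgebra $\fs_\alpha\cong\mathfrak{sl}_2(\C)$ spanned by $\alpha$, $E$ and $\theta E$ with some $E\in\fg_\alpha$. It commutes with $\ker\alpha$, and the plane $\fs_\alpha\cap\fp_\C$ contains nonzero nilpotent vectors. One can choose $\fs_\alpha$ to be the complexification of a subalgebra $\mathfrak{su}(2)\subset\fg$.

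\begin{lemma}\label{L2.2}
Let $V$ be a finite-dimensional $G$-module, $\alpha\in\Sigma_0$, and let $e\in\fs_\alpha\cap\fp_\C$ be nonzero and nilpotent. Let $s\in\ker\alpha$ be generic, in the sense that every root or weight of $V$ vanishing at $s$ vanishes on $\ker\alpha$. Then $\xi=s+e$ is regular, $p(\xi)=p(s)$ and $\fp^\xi=(\ker\alpha)_\C\oplus\C e$. If $v\in V$ and $\xi v=0$, then $\fp^\xi v=0$.
\end{lemma}

\begin{proof}
The sum $s+e$ is the Jordan decomposition of $\xi$. The $\fs_\alpha$-module $\fg^s=\fl\oplus\sum_{k\ne0}\fg_{k\alpha}$ has only odd-dimensional irreducible summands, because all $k$ are integers. Their number equals both $\dim\fl$ and $\dim(\fg^s)^e=\dim\fg^\xi$. Hence $\xi$ is regular, and the formula for $\fp^\xi$ follows by counting dimensions. The vectors $s+te$, $t\ne0$, are conjugate under $\exp(\fs_\alpha\cap\fk_\C)$, so $p(\xi)=p(s)$. Finally, $\xi v=0$ implies $sv=ev=0$, and $sv=0$ implies $(\ker\alpha)v=0$.
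\end{proof}

\subsection{Momentum ray transforms and Fourier expansions}

We have $TM=G\times_K\fp$, and the geodesic flow is $(g,\xi)\mapsto(g\exp t\xi,\xi)$. For a finite-dimensional complex $G$-module $V$, let $\Pc$ be the $\Ac$-module of $K$-equivariant polynomial maps $\vp:\fp\to V$. If $\vp$ is homogeneous of degree $m$, then
$$
f_\ell(g,\xi)=\ell\big(g\vp(\xi)\big)\qquad(\ell\in V^*)
$$
are rank $m$ tensor fields. We call them the {\it fields of $\vp$}. The inner derivative becomes
$$
(d\vp)(\xi)=\xi\,\vp(\xi),
$$
where $\xi$ acts on $V$ as an element of $\fg$.

The transform $I$ is s-injective in rank $m$ if and only if, for every $V$, each $\vp$ of degree $m$ whose fields are annihilated by $I$ belongs to $d\Pc$. The same holds for $R$. Indeed, every field is uniquely a sum of a solenoidal field and a potential one \cite{CS}. If the null-space contains a nonzero solenoidal field, then by the Peter--Weyl theorem it contains a nonzero finite-dimensional $G$-module of such fields. Evaluation at $o$ represents this module as the set of fields of one $\vp\notin d\Pc$. Conversely, suppose all $f_\ell$ are potential. Their potentials orthogonal to $\ker d$ depend on $\ell$ linearly and equivariantly, so $\vp\in d\Pc$.

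A map $\vp\in\Pc$ is determined by its restriction to $\fa$. We expand the restriction as
$$
\vp(H)=\sum_\lambda\vp_\lambda(H)\qquad(H\in\fa),
$$
where $\vp_\lambda(H)$ has weight $\lambda$. Only $\lambda\in\Gamma^*$ occur, because $\exp\Gamma$ fixes $\vp(H)$. The group $\widetilde K/K$ acts on $\Pc$ by $(k\vp)(\xi)=k\vp(\Ad k^{-1}\xi)$, and an element $\exp H_0\in F$ multiplies $\vp_\lambda$ by $e^{\I\lambda(H_0)}$. Therefore
$$
\Pc=\bigoplus_{\chi\in\Gamma^*/2Q}\Pc_\chi,\qquad
\Pc_\chi=\{\vp\mid\vp_\lambda=0\ \mbox{for}\ \lambda\notin\chi\}.
$$
The operator $d$ multiplies $\vp_\lambda$ by $\I\lambda$. So it preserves each $\Pc_\chi$ and is injective on $\Pc_\chi$ for $\chi\ne0$.

\begin{lemma}\label{L2.3}
The $\Ac$-module $\Pc_\chi$ has a finite homogeneous basis. The values of the basis elements at any regular $\xi\in\fp_\C$ are linearly independent.
\end{lemma}

\begin{proof}
Averaging over $\widetilde K$ against a character is a graded $\Ac$-linear projection of $\C[\fp]\otimes V$ onto $\Pc_\chi$. By (K1), $\Pc_\chi$ is a graded projective module, so it is free. Suppose a combination $b$ of basis elements with constant coefficients vanishes at $\xi$. Then $b$ vanishes on $\Ad(\widetilde K)\xi$, and hence on $\bK\xi$. Thus $b=\sum(p_i-p_i(\xi))\psi_i$ with polynomial maps $\psi_i$. Applying the projection, we may take $\psi_i\in\Pc_\chi$. It follows that the coefficients of $b$ are zero. In particular, the basis has at most $\dim V$ elements.
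\end{proof}

Define the momentum ray transform $I^k$ by inserting the weight $t^k$ into \eqref{1.1}. On the geodesic $g\exp(tH)o$, the transform $I^kf_\ell$ takes the value $\ell\big(g\,(I^k\vp)(H)\big)$, where
\begin{equation}
(I^k\vp)(H)=\sum_\lambda\vp_\lambda(H)\int_0^1t^ke^{\I t\lambda(H)}\,\md t\qquad(H\in\Gamma).
\label{2.1}
\end{equation}

\begin{lemma}\label{L2.4}
Let $\vp\in\Pc$ be homogeneous of degree $m\ge1$. Its fields are annihilated by $R$ if and only if $\vp_0=0$. They are annihilated by $I$ if and only if
\begin{equation}
\vp_\lambda|_{\ker\lambda}=0\quad\mbox{for all}\ \lambda\in\Gamma^*,\ \mbox{including}\ \lambda=0.
\label{2.2}
\end{equation}
\end{lemma}

\begin{proof}
Integration over $\fa/\Gamma$ picks out the zero weight, which gives the first statement. By \eqref{2.1}, $(I^0\vp)(H)=\sum_{\lambda(H)=0}\vp_\lambda(H)$, and the summands lie in different weight spaces. It remains to note that $\vp(0)=0$ and that $\Gamma\cap\ker\lambda$ is a full lattice in $\ker\lambda$.
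\end{proof}

Suppose $\vp\in\Pc_\chi$ is homogeneous of degree $m\ge0$ and $\vp_0=0$. The set $\Lambda=\{\lambda\mid\vp_\lambda\ne0\}$ is $W$-invariant. So
$$
\prod_{\lambda\in\Lambda}(\tau-\I\lambda)=\sum_kc_k\tau^k\quad\mbox{with}\quad c_k\in\Ac,\ c_0\ne0,
$$
and $\sum c_kd^k\vp=0$. The rational equivariant map
\begin{equation}
u=-\frac1{c_0}\sum_{k\ge1}c_k\,d^{k-1}\vp
\label{2.3}
\end{equation}
is homogeneous of degree $m-1$ and satisfies
\begin{equation}
du=\vp,\qquad u|_\fa=\sum_{\lambda\in\Lambda}\frac{\vp_\lambda}{\I\lambda}.
\label{2.4}
\end{equation}
By \eqref{2.1}, $u(H)=(I^1\vp)(H)$ whenever $H\in\Gamma$ and $c_0(H)\ne0$. Thus $u$ extends the first moment to complex directions.

\begin{lemma}\label{L2.5}
If $\vp$ satisfies \eqref{2.2}, then $u|_\fa$ is a polynomial and $\Delta^Nu\in\Pc_\chi$ for some $N$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{2.4}. Let $k$ run over the complexification of $K_0$ and $H$ over the regular vectors of $\fa_\C$. The map $(k,H)\mapsto\Ad(k)H$ is a submersion, and its image is $\{\Delta\ne0\}$ by (K3). Since $u(\Ad(k)H)=k\,u(H)$, the rational map $u$ is locally bounded on this set and has no poles there.
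\end{proof}

\section{Null-space of the ray transform}\label{Ray}

\begin{theorem}\label{Th1}
Let $M$ be a compact connected Riemannian symmetric space and $m\ge1$. The ray transform is s-injective in rank $m$ if and only if $M$ has no $C_n$-factor with $2n-1\le m$.
\end{theorem}

By the classification in \cite[Chapter X]{He}, the possible $C_n$-factors are the spheres $\Sb^k$, $k\ge2$ (with $n=1$), the complex quadrics of complex dimension at least $3$ (with $n=2$), the space $E_7/E_6U(1)$ (with $n=3$), and
$$
Sp(n),\quad \frac{Sp(n)}{U(n)},\quad \frac{SU(2n)}{S(U(n)\times U(n))},\quad \frac{SO(4n)}{U(2n)},\quad \frac{Sp(2n)}{Sp(n)\times Sp(n)}.
$$

\begin{corollary}\label{Cor}
The following statements are equivalent: $M$ is infinitesimally rigid; every $1$-form on $M$ with zero integrals over closed geodesics is exact; no round sphere of dimension at least two is a direct factor of $M$.
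\end{corollary}

Condition \eqref{2.2} is inherited by the components of $\vp$ in the modules $\Pc_\chi$. We therefore treat the classes $\chi$ separately.

\subsection{The zero class}

Here $d$ may have a kernel, and the first moment has to be corrected by a first integral. If $\Sigma$ is empty, Lemma \ref{L2.5} already gives $u\in\Pc$, so we assume $\Sigma\neq\emptyset$. Elements of $\Pc_0$ are $\widetilde K$-equivariant, and their values are fixed by the center of $G$. We may thus assume that $V$ is a $\bG$-module.

Define $(d_i\vp)(\xi)=\nabla p_i(\xi)\,\vp(\xi)$ and $D=(d_1,\dots,d_r):\Pc_0\to\Pc_0^r$. Since $\xi$ is the gradient of $\la\xi,\xi\ra/2\in\Ac$, the operator $d$ is an $\Ac$-linear combination of the $d_i$. In the basis of Lemma \ref{L2.3}, the operators are given by matrices $d(c)$ and $D(c)$ that depend polynomially on $c\in\C^r$. For a regular $\xi$, put $V_\xi=\{\vp(\xi)\mid\vp\in\Pc_0\}$. By Lemma \ref{L2.3} and (K2), evaluation at $\xi$ gives the identifications
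\begin{equation}
\ker d(p(\xi))=\{v\in V_\xi\mid\xi v=0\},\qquad
\ker D(p(\xi))=\{v\in V_\xi\mid\fp^\xi v=0\}.
\label{3.1}
\end{equation}

\begin{lemma}\label{L3.3}
The rank of $D(c)$ is independent of $c\in\C^r$.
\end{lemma}

\begin{proof}
Let $\bL\subset\bG$ be the centralizer of $\fa$; it is connected. Put $z=\dim V^{\bL}$. For a real regular $H\in\fa$, the space $V_H$ consists of all vectors fixed by the stabilizer of $H$ in $\widetilde K$. To see this, extend such a vector equivariantly to the compact orbit of $H$, approximate by polynomials, and average. The stabilizer acts through $\bL$ and has complexified Lie algebra containing $\fl\cap\fk_\C$. So \eqref{3.1} gives $\ker D(p(H))=V^{\bL}$. The points $p(H)$ are Zariski dense, and hence $\dim\ker D(c)\ge z$ everywhere.

The set where this inequality is strict is closed and invariant under the dilations $p(\xi)\mapsto p(t\xi)$. If it is nonempty, it contains $0$. It therefore suffices to prove that $\dim\ker D(0)\le z$.

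In the notation of (K4), choose $h=\sum a_ih_i$ with $[h,E_i]=2E_i$ for all $i$; then $a_i>0$. Put $E=\sum\sqrt{a_i}\,E_i$. The triple $(h,E,-\theta E)$ spans a $\theta$-invariant subalgebra $\fs\cong\mathfrak{sl}_2(\C)$, and
$$
e=h+\I(E-\theta E)
$$
is a nonzero nilpotent vector of $\fs\cap\fp_\C$. All eigenvalues of $\ad h$ are even, and $\bG^h=\bL$. Hence $\dim\fg^e=\dim\fl$. So $e$ is regular, and $p(e)=0$.

We need two facts on a nilpotent vector $e$ in such a subalgebra $\fs$. First, $\bG^e$ is generated by its identity component and the centralizer $\bG^{\fs}$ \cite[Section 3.7]{CM}. Second, if all eigenvalues of $\ad h$ are even, then the $\bG$-modules $\C[\bG/\bG^e]$ and $\C[\bG/\bG^h]$ are isomorphic; this is the even case of McGovern's formula \cite{Mc}. By Frobenius reciprocity,
\begin{equation}
\dim V^{\bG^e}=z.
\label{3.2}
\end{equation}

Let us show that $\bG^{\fs}\subset\bK$. An element $g\in\bG^{\fs}$ belongs to $\bL$. So $g=ka$, where $k\in\bK\cap\bL$ and $a\in\exp(\ad\fa_\C)$. The element $g\,\theta(g)^{-1}=a^2$ also centralizes $\fs$, and thus fixes $E$. It then acts trivially on all simple root spaces, which gives $a^2=1$. Hence $\theta(g)=g$.

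A vector $v\in V_e$ is fixed by $\bK^e$. If also $\fp^ev=0$, then $v$ is annihilated by $\fg^e=\fk^e\oplus\fp^e$ and fixed by $\bG^{\fs}$. So $v\in V^{\bG^e}$. Now \eqref{3.1} and \eqref{3.2} give $\dim\ker D(0)\le z$.
\end{proof}

\begin{lemma}\label{L3.4}
If a homogeneous $\vp\in\Pc_0$ satisfies \eqref{2.2}, then $\vp\in d\Pc_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{L2.5}, the coordinates of $Du$ in our basis are rational functions on $\C^r$ with poles only on $\{\Delta=0\}$. The irreducible components of this hypersurface are the sets $p((\ker\alpha)_\C)$, $\alpha\in\Sigma_0$.

By Lemma \ref{L2.2} and \eqref{3.1}, each component contains a point $c$ with $\ker d(c)=\ker D(c)$. We have $\ker D\subset\ker d$ everywhere, and $D$ has constant rank. So the two matrices have the same kernel and constant rank near $c$. Consequently $D=Bd$ for a rational matrix $B$ without a pole at $c$. Then $Du=B\vp$ has no pole at $c$. The polar set of a rational function is a union of hypersurfaces, so $Du\in\Pc_0^r$.

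By Lemma \ref{L3.3}, the cokernel of $D$ is locally free and hence has no torsion. Since $\Delta^NDu\in D\Pc_0$, there is $\tilde u\in\Pc_0$ with $D\tilde u=Du$. It follows that $d\tilde u=du=\vp$.
\end{proof}

\subsection{Nonzero classes}

We first introduce coordinates for a $C_n$-factor. By (K4), the factor determines a subalgebra $\mathfrak{sp}_{2n}(\C)\subset\fg_\C$ on which $\theta$ is the Chevalley involution. We can realize it by the matrices
$$
\begin{pmatrix}X&Z\\ Z'&-X^T\end{pmatrix},\qquad Z=Z^T,\quad Z'=Z'^T,
$$
so that $\theta$ changes the signs of $Z$ and $Z'$, and the complex span of the $\alpha_i$ is given by $X=0$, $Z=Z'=\mathrm{diag}(x_1,\dots,x_n)$. The root $\alpha_i$ is a constant multiple of $x_i$.

Let $\fq\subset\fp_\C$ be the space of triples $(Z,Z',y)$, where $y\in\fa_\C$ is orthogonal to all $\alpha_i$. It contains $\fa_\C$. The subgroup $GL_n\subset Sp_{2n}(\C)$ acts on $V$, and it acts on $\fq$ by
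$$
(Z,Z',y)\mapsto(gZg^T,\ g^{-T}Z'g^{-1},\ y).
$$
Restrictions of elements of $\Pc$ to $\fq$ are $GL_n$-equivariant. A generic pair $(Z,Z')$ is equivalent to a pair of equal diagonal matrices. In particular, the polynomial $\delta=x_1^2\cdots x_n^2\in\Ac$ satisfies
\begin{equation}
\delta|_\fq=\det Z\,\det Z'.
\label{3.3}
\end{equation}

\begin{lemma}\label{L3.5}
Let $\chi\ne0$, and let $\vp\in\Pc_\chi$ be homogeneous of degree $m\ge1$ and satisfy \eqref{2.2}. If $u$ is not a polynomial, then $M$ has a $C_n$-factor with $2n-1\le m$.
\end{lemma}

\begin{proof}
By Lemma \ref{L2.1}, the set of roots proportional to elements of $\chi$ is either empty or the set of long roots of one $C_n$-factor. Let $\Delta'\in\Ac$ be the product of all other roots. The restrictions of $c_0$ and $\Delta'$ to $\fa$ are coprime. Then $c_0$ and $\Delta'$ are coprime in $\C[\fp]$, because a common factor is homogeneous and has nonzero restriction to $\fa$. The reduced denominator of $u$ divides both $c_0$ and $\Delta^N$. Hence the $C_n$-factor exists, and $w=\delta^ku\in\Pc_\chi$ for some $k$. We take the least such $k$, so $k\ge1$. Then
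\begin{equation}
dw=\delta^k\vp,\qquad\deg w=m-1+2nk.
\label{3.4}
\end{equation}
There is nothing more to prove for $n=1$, so let $n\ge2$.

We write $z\oplus A$ for a block diagonal matrix with blocks of orders $1$ and $n-1$, and $\mathbf 1$ for the identity matrix of order $n-1$. The space $(\ker\alpha_1)_\C$ consists of the vectors $s=(0\oplus A,0\oplus A,y)$ with diagonal $A$. Lemma \ref{L2.2} applies to $e=(0,1\oplus0,0)$.

Suppose $w(s+e)=0$ for all $s\in\ker\alpha_1$. By Lemmas \ref{L2.2} and \ref{L2.3}, the coordinates of $w$ in a basis of $\Pc_\chi$ then vanish on $\ker\alpha_1$. Being $W$-invariant, they are divisible by $\delta$, contrary to the choice of $k$. We can therefore write
\begin{equation}
w(0\oplus A,\ t\oplus B,\ y)=t^jv(A,B,y)+O(t^{j+1}),\qquad v\ne0.
\label{3.5}
\end{equation}
Let $v_{ab}$ be the part of $v$ of degree $a$ in $A$ and degree $b$ in $B$. We prove three statements.

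(i) {\it $j\ge2k$.} Consider the part of $w(z\oplus A,z'\oplus B,y)$ of a fixed total degree less than $2k$ in $(z,z')$. It vanishes on $\fa$, because $u|_\fa$ is a polynomial and so $x_1^{2k}$ divides $w|_\fa$. It is also equivariant under $GL_1\times GL_{n-1}$. Hence it vanishes identically.

(ii) {\it If $v_{ab}\ne0$, then $b\ge(n-1)j$.} Let
$$
Z=0\oplus\mathbf 1,\qquad Z'=\begin{pmatrix}z'&\eta^T\\ \eta&B\end{pmatrix},\qquad
g=\begin{pmatrix}1&0\\ B^{-1}\eta&\mathbf 1\end{pmatrix},
$$
where $\det B\ne0$. The element $g$ fixes $Z$ and takes $Z'$ to $t\oplus B$ with $t=\det Z'/\det B$. The polynomials $\det Z'$ and $\det B$ are coprime. So, by \eqref{3.5}, $(\det Z')^j$ divides $w(Z,Z',y)$. By equivariance, the same holds for every $Z$ of rank $n-1$. For such $Z$, the polynomial $w(Z,Z',y)$ has no terms of degree less than $nj$ in $Z'$. This gives $j+b\ge nj$.

(iii) {\it $v_{ab}\ne0$ for some $a\ge b$.} The map $v$ is $GL_{n-1}$-equivariant, so it is nonzero at some generic $s\in\ker\alpha_1$. By \eqref{3.3} and \eqref{3.4}, $(s+te)\,w(s+te)=0$. Lemma \ref{L2.2} shows that $\ker\alpha_1$ annihilates $w(s+te)$ for all $t\ne0$, and hence annihilates $v(s)$. In particular, $Hv(s)=0$ for $H=(0\oplus\mathbf 1,0\oplus\mathbf 1,0)$. Let $h\in\mathfrak{sp}_{2n}(\C)$ be given by $X=0\oplus\mathbf 1$, $Z=Z'=0$. Equivariance gives $hv_{ab}=2(a-b)v_{ab}$. The element $\exp(\I\pi H/2)$ fixes $v(s)$ and conjugates $h$ to $-h$. So $v(s)$ has a nonzero component with a non-negative eigenvalue of $h$.

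Statements (i)--(iii) give
$$
\deg w\ge j+a+b\ge(2n-1)j\ge2k(2n-1).
$$
By \eqref{3.4}, $m\ge1+2k(n-1)\ge2n-1$.
\end{proof}

\subsection{Non-potential fields in the null-space}

\begin{proof}[Proof of Theorem \ref{Th1}]
Lemmas \ref{L2.4}, \ref{L3.4} and \ref{L3.5} prove the ``if'' part. For the converse, let $M_1$ be a $C_n$-factor and $m\ge2n-1$. The pull-back to $M$ of a rank $m$ field annihilated by $I$ on $M_1$ is annihilated by $I$. The restriction of a potential field to the totally geodesic submanifold $M_1$ is potential. So we may assume $M=M_1$.

By the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{He2}, there is an irreducible module $V_1$ with highest weight $\alpha_1$ on $\fa$ and with a $K$-fixed vector whose component of that weight is nonzero. Regard this vector as a constant element of $\Pc$, and let $v\ne0$ be its component in the class $\chi=\alpha_1+2Q$. This class consists of the integer combinations $\sum k_i\alpha_i$ with $\sum k_i$ odd. Weights of $V_1$ have length at most $|\alpha_1|$, so only the weights $\pm\alpha_i$ occur in $v$. Define
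\begin{equation}
\vp(\xi)=v\otimes\nabla\delta(\xi)\otimes\xi^{\otimes(m-2n+1)}\in V_1\otimes\fg_\C^{\otimes(m-2n+2)}.
\label{3.6}
\end{equation}
This is an element of $\Pc_\chi$ of degree $m$. On $\fa$, all factors except $v$ have weight zero, and $\nabla\delta$ vanishes on each $\ker\alpha_i$. Hence $\vp$ satisfies \eqref{2.2}.

Let $u_1$ be the rational map \eqref{2.3} constructed from $v$. If $\vp\in d\Pc$, then $\vp$ has a potential in $\Pc_\chi$. Comparing restrictions to $\fa$, we see that this potential equals
$$
u_1(\xi)\otimes\nabla\delta(\xi)\otimes\xi^{\otimes(m-2n+1)}.
$$
The map $u_1|_\fq$ is nonzero and homogeneous of degree $-1$, and $\delta u_1$ is a polynomial. So $u_1|_\fq$ has a pole along one of the hypersurfaces $\det Z=0$, $\det Z'=0$. By \eqref{3.3}, $\nabla\delta\ne0$ at generic points of both. The displayed map is therefore not a polynomial, and $\vp\notin d\Pc$.
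\end{proof}

\section{Null-space of the flat Radon transform}\label{Flat}

\begin{theorem}\label{Th2}
Let $M$ be an irreducible symmetric space of compact type. If $M$ is adjoint, then $R$ is s-injective in rank $1$. The space $M$ is rigid in the sense of Guillemin if and only if it is adjoint and $\Sigma$ is not of type $A_r$, $r\ge2$.
\end{theorem}

The excluded adjoint spaces are those covered by $SU(r+1)$, $SU(r+1)/SO(r+1)$ or $SU(2r+2)/Sp(r+1)$ with $r\ge2$, or by $E_6/F_4$.

We have to derive \eqref{2.2} from the single equation $\vp_0=0$. The moments let us do this one weight at a time.

\subsection{Momentum ray transforms on the two-dimensional sphere}

\begin{lemma}\label{L4.2}
Let $0\le a\le b$, and let $\psi$ be a rank $a$ symmetric tensor field on the unit sphere $\Sb^2$. Suppose that, for every unit speed great circle $\gamma$, the Fourier coefficients of $\psi(\gamma(t),\dot\gamma(t))$ with numbers $-b,-b+2,\dots,b$ vanish. Then all its Fourier coefficients with numbers $j\equiv b\pmod2$ vanish.
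\end{lemma}

\begin{proof}
A Killing $1$-form is constant along great circles and can be chosen nonzero on a given one. Multiplying by its powers, we may assume $a=b$. Regard $\psi(x)$ as a tensor on $\R^3$ whose contraction with $x$ is zero. The frequencies $j\equiv b\pmod 2$ come exactly from the part of $\psi$ whose Cartesian components are even in $x$. We replace $\psi$ by this part and show that $\psi=0$.

Extend $\psi$ to $\R^3\setminus\{0\}$ as a field homogeneous of degree $-2$. For linearly independent $x,\xi\in\R^3$, consider the Euclidean moments
$$
(J^k\psi)(x,\xi)=\int_{-\infty}^\infty\tau^k\la\psi(x+\tau\xi),\xi^b\ra\,\md\tau\qquad(0\le k\le b).
$$
The integrand equals $\tau^{k-b}\la\psi(x+\tau\xi),(-x)^b\ra$. So it is $O(\tau^{-2})$, locally uniformly, together with all its derivatives in $(x,\xi)$. If $x=\gamma(0)$ and $\xi=\dot\gamma(0)$, the substitution $\tau=\tan t$ gives
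$$
(J^k\psi)(x,\xi)=\frac12\int_0^{2\pi}\sin^kt\,\cos^{b-k}t\ \psi\big(\gamma(t),\dot\gamma(t)\big)\,\md t=0.
$$
Homogeneity and an affine change of $\tau$ reduce the general case to this one. Thus $J^0\psi=\dots=J^b\psi=0$.

Let $\psi_i$ be the rank $b-1$ field obtained by setting one index of $\psi$ equal to $i$. It is again even, homogeneous of degree $-2$, and has zero contraction with $x$. Differentiation under the integral gives the identity from the proof of \cite[Theorem 3.1]{KMSS}:
$$
b\,J^k\psi_i=\frac{\partial(J^k\psi)}{\partial\xi^i}-\frac{\partial(J^{k+1}\psi)}{\partial x^i}\qquad(0\le k\le b-1).
$$
After $b$ steps we obtain $J^0\psi_{i_1\dots i_b}=0$. Each component of $\psi$ is therefore an even function with zero integrals over great circles. By Funk's theorem \cite{Fu}, $\psi=0$.
\end{proof}

\subsection{Passing from shorter weights to longer ones}

For $\beta\in\Sigma_0$, put $\beta^\vee=2\beta/|\beta|^2$.

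\begin{lemma}\label{L4.3}
Let $\vp\in\Pc_0$ satisfy $\vp_0=0$ but not \eqref{2.2}. Let $\lambda=2\mu$, $\mu\in Q$, be a shortest weight for which $q=\vp_\lambda|_{\ker\lambda}\ne0$. Then $\mu$ is not a multiple of a root. If $\beta\in\Sigma_0$ and $l=\la\mu,\beta^\vee\ra\ge2$, then $q$ is divisible by $(\beta|_{\ker\lambda})^{l-1}$.
\end{lemma}

\begin{proof}
Fix $\beta\in\Sigma_0$ and write $\lambda=\nu+l\beta$, where $\nu\perp\beta$ and $l=\la\mu,\beta^\vee\ra$. Choose a root subalgebra $\fs_\beta$ with real form $\mathfrak{su}(2)\subset\fg$. The plane $\fs_\beta\cap\fp$ is the tangent plane of the unit sphere $SU(2)/U(1)$, and $\beta/|\beta|^2$ is a unit vector for this sphere. Let $V'$ be the sum of the weight spaces of $V$ with weights $\lambda_j=\nu+j\beta$. It is an $SU(2)$-module. Let $\vp'(\eta,s)$ be the $V'$-component of $\vp(\eta+s)$, for $\eta\in\fs_\beta\cap\fp$ and $s\in\ker\beta$. This map is $U(1)$-equivariant in $\eta$.

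As in Section \ref{Prelim}, a $U(1)$-equivariant map into $V'$ of degree $a$ in $\eta$ defines rank $a$ fields on $\Sb^2$. Their $j$th Fourier coefficients vanish on all great circles if and only if the value of the map at $\beta/|\beta|^2$ has no component of weight $\lambda_j$.

Suppose $\nu=0$. Then $\mu$ is an integer multiple of $\beta$, so $l$ is even. We apply Lemma \ref{L4.2} with $a=b=0$ to $\vp'(0,s)$. Since $\vp_0(s)=0$, we get $\vp_\lambda(s)=0$ for all $s\in\ker\beta$. As $\lambda\ne0$, this means $q=0$, a contradiction. This proves the first statement.

Now let $\nu\ne0$ and $l\ge2$. Use $\nu$ as one coordinate on $\ker\beta$, and let $s'$ denote the others. On $V'$, the operator $d$ acts as $\I\nu+\eta$. Division with remainder in the variable $\nu$ gives
$$
\vp'=(\I\nu+\eta)\,w+\sum_a\psi_a(\eta,s'),
$$
where $\psi_a$ is $U(1)$-equivariant, has degree $a$ in $\eta$, and is independent of $\nu$. Let $\psi_{aj}(s')$ be the component of weight $\lambda_j$ of $\psi_a(\beta/|\beta|^2,s')$. The functions $(\beta,s')$ are coordinates on each hyperplane $\ker\lambda_j$, and
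$$
\vp_{\lambda_j}|_{\ker\lambda_j}=\sum_a\beta^a\,\psi_{aj}(s').
$$
For $|j|<l$ we have $|\lambda_j|<|\lambda|$, so $\psi_{aj}=0$ for all $a$. Lemma \ref{L4.2} with $b=l-2$ now gives $\psi_{al}=0$ for $a\le l-2$.
\end{proof}

Let $\mu\in Q$ not be a multiple of a root. For a plane $P$ spanned by $\mu$ and a root, let $l(P)$ be the maximum of $\la\mu,\beta^\vee\ra$ over $\beta\in\Sigma_0\cap P$. Put
$$
N(\mu)=\sum_P\max\{l(P)-1,0\}.
$$
Roots from different planes have non-proportional restrictions to $\ker\mu$. So, in the situation of Lemma \ref{L4.3},
\begin{equation}
\deg q\ge N(\mu).
\label{4.1}
\end{equation}

\begin{lemma}\label{L4.4}
Let $\Sigma_0$ be irreducible, and let $\mu\in Q$ not be a multiple of a root. Then $N(\mu)\ge2$. If $\Sigma_0$ is not of type $A_r$, then $N(\mu)\ge3$.
\end{lemma}

\begin{proof}
Put $l=\max_\beta\la\mu,\beta^\vee\ra$. If $l\ge4$, we are done, so let $l\le3$. A dominant element of $Q$ whose pairings with all coroots are at most $1$ is zero, since minuscule weights do not lie in $Q$. In particular, $l\ge2$. We use the tables of \cite{Bo} and normalize $\mu$ by automorphisms of $\Sigma_0$. Two non-proportional roots lie in different planes $P$ exactly when their span does not contain $\mu$.

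{\it Type $A_r$.} The case $l=3$ is clear. If $l=2$, the coordinates of $\mu$ belong to $\{0,\pm1\}$, and $\mu=\ve_1+\ve_2-\ve_3-\ve_4+\cdots$. Each of the roots $\ve_1-\ve_3$, $\ve_1-\ve_4$ contributes $1$.

{\it Type $B_r$.} Here $\mu=\ve_1+\dots+\ve_k$ with $k\ge3$. Each of the roots $\ve_1,\ve_2,\ve_3$ contributes $1$.

{\it Types $C_r$, $r\ge3$, and $D_r$, $r\ge4$.} The coordinates $\mu_1\ge\mu_2\ge\dots\ge0$ have an even sum, and $\mu_1+\mu_2\le3$. If $\mu=\ve_1+\dots+\ve_k$ with $k\ge4$, or if $\mu=2\ve_1$ in type $D_r$, then each root $\ve_1+\ve_i$, $i=2,3,4$, contributes $1$. Otherwise $\mu=2\ve_1+\ve_2+\dots+\ve_k$ with $k\ge3$. Then $\ve_1+\ve_2$ contributes $2$ and $\ve_2+\ve_3$ at least $1$.

{\it Type $G_2$.} The highest coroot has coefficients $2$ and $3$. A dominant $\mu$ with $l\le3$ is thus a fundamental weight. Both fundamental weights are roots, so this case does not occur.

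{\it Types $F_4,E_6,E_7,E_8$.} Let $\mu$ be dominant and let $\beta_0$ be the highest short root, so that $l=\la\mu,\beta_0^\vee\ra$. There are adjacent simple roots $\gamma_1,\gamma_2$, of the same length as $\beta_0$, with the following properties: $\beta_0$ is the fundamental weight of $\gamma_1$, and $\gamma_1^\vee,\gamma_2^\vee$ enter $\beta_0^\vee$ with coefficients $2,3$. Their numbers in \cite{Bo} are $(4,3)$, $(2,4)$, $(1,3)$, $(8,7)$ respectively.

If $\la\mu,\gamma_1^\vee\ra>0$, then $\mu-\beta_0$ is dominant and $\la\mu-\beta_0,\beta_0^\vee\ra\le1$. This gives $\mu=\beta_0$, which is excluded. Hence $\la\mu,\gamma_1^\vee\ra=0$. Also $3\la\mu,\gamma_2^\vee\ra\le l$. The roots $\beta_0$, $\beta_1=\beta_0-\gamma_1$ and $\beta_2=\beta_1-\gamma_2$ are linearly independent and satisfy
$$
\la\mu,\beta_i^\vee\ra\ge2,\qquad\la\beta_i,\beta_j^\vee\ra=1\quad(i\ne j).
$$
If $l=3$, they lie in at least two planes, so $N(\mu)\ge2+1$. If $l=2$, they lie in three different planes. Otherwise $\mu=\frac23(\beta_i+\beta_j)$ for some $i\neq j$, and its pairing with the third coroot would be $4/3$.
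\end{proof}

\subsection{Guillemin rigidity}

\begin{proof}[Proof of Theorem \ref{Th2}]
Let $M$ be adjoint, so that $\Pc=\Pc_0$. Let $\vp$ have degree $m$ and satisfy $\vp_0=0$. Assume that $m=1$, or that $m=2$ and $\Sigma$ is not of type $A_r$, $r\ge2$. If \eqref{2.2} failed, Lemma \ref{L4.3} would give $r\ge2$ and a nonzero polynomial $q$ of degree $m$. By \eqref{4.1} and Lemma \ref{L4.4}, $\deg q>m$, a contradiction. Thus \eqref{2.2} holds, and $\vp\in d\Pc$ by Lemma \ref{L3.4}.

It remains to see that the other spaces are not rigid. Both constructions below are known from \cite{GG,GG2}.

Suppose $M$ is not adjoint. The nontrivial finite group $\widetilde K/K$ acts freely on $M$ from the right, and it acts on every maximal flat torus by translations. Let $h$ be a function with zero average over each orbit of this group. Then the product of $h$ and the metric tensor is annihilated by $R$. If this product is potential, its potential is a conformal Killing field. Conformal Killing fields form a finite-dimensional space, while such functions $h$ do not.

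Suppose $\Sigma$ is of type $A_r$, $r\ge2$. Let $\sigma\in\Ac$ restrict to $\sum\ve_i^3$ on $\fa$. For $h\in C^\infty(M)$, define the rank $2$ field
$$
f(x,\xi)=\la\nabla h(x),\nabla\sigma(\xi)\ra.
$$
If $\xi$ is a parallel field on a maximal flat torus, then so is $\nabla\sigma(\xi)$. Hence $Rf=0$. Choose $h$ equal to $\sin\lambda$ on the embedded torus $\fa/\Gamma$, where $\lambda=2(2\ve_1-\ve_2-\ve_3)\in2Q$. The geodesic through $o$ in the direction $H=\ve_2-\ve_3$ is closed. We have $\lambda(H)=0$ and $\lambda(\nabla\sigma(H))\ne0$, so $f$ is a nonzero constant along this geodesic. Thus $If\ne0$, and $f$ is not potential.
\end{proof}

\end{document}
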